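# Putinar certificates of linear degree, by dissolving the constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a semialgebraic set with an Archimedean description that satisfies the linear independence constraint qualification (LICQ). We prove that every polynomial $f$ of degree $d$ that is positive on $S$ has a Putinar certificate of degree $O\big(d\,(\max_S f/\min_S f)^{1/4}\big)$. The constant depends only on the constraints. The bound is optimal in both parameters simultaneously whenever $S$ has dimension at least four or has a corner. As consequences, we determine the exact rate $\Theta(1/r)$ of the sum-of-squares hierarchy for volume computation and prove a conjecture of Baldi and Kočvara. Without any constraint qualification, we obtain a degree bound that is linear in $d$ up to logarithms.

## 1. Introduction

Fix $g_1,\dots,g_m,h_1,\dots,h_l\in\mathbb R[x_1,\dots,x_n]$ such that $S=\{g\ge0,\ h=0\}$ is nonempty. Let $Q_r$ be the cone of polynomials
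$$\sigma_0+\sum_i\sigma_ig_i+\sum_j\lambda_jh_j,$$
where the $\sigma_i$ are sums of squares (SOS), the $\lambda_j$ are polynomials, and every term has degree at most $r$.

We assume throughout that $Q=\bigcup_rQ_r$ is *Archimedean*: $R-|x|^2\in Q$ for some $R$. Putinar's theorem [P] then says that every polynomial positive on $S$ lies in $Q$. After rescaling, we assume that $S\subset(-1,1)^n$ and $g_i<1$ on $S$.

*LICQ* holds at $x\in S$ if the gradients of the $h_j$ and of those $g_i$ that vanish at $x$ are linearly independent.

Write $\|\cdot\|_Y$ for the supremum norm on $Y$. For $f>0$ on $S$, put
$$\kappa(f)=\frac{\max_Sf}{\min_Sf},\qquad \kappa_\square(f)=\frac{\|f\|_{[-1,1]^n}}{\min_Sf}.$$
Then $\kappa\le\kappa_\square$, and the ratio can be exponential in $d=\deg f$. The *effective Putinar problem* asks for the least $r$ with $f\in Q_r$, as a function of the degree and the condition number.

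### Previous results

Nie and Schweighofer [NS] gave an exponential bound. Baldi and Mourrain [BM] proved $r=O(d^{3.5nL}\kappa_\square^{2.5nL})$, where $L\ge1$ is a Łojasiewicz exponent, equal to $1$ under LICQ. The exponent of $\kappa_\square$ was lowered to $7L+3$ in [BMP] and to $2L$ in [HVZ]. The latter proof passes through a condition number of order $(d^2\kappa_\square)^{2L}$, so its bound is at least quartic in $d$.

The problem at *fixed degree* was settled in October 2026.

- Blomenhofer et al. [B+] announced, with Lean certificates, the worst-case degree needed for $f+\varepsilon$ when $f\ge0$ is fixed. It is $\Theta(\varepsilon^{-1/2}\log^2(1/\varepsilon))$ in general and $\Theta(\varepsilon^{-1/4})$ under LICQ. Their constants depend on $f$, or, for the cube, on $n$ and $d$.
- Zhao and Gan [ZG] proved the general bound uniformly over normalized polynomials of bounded degree. They also obtained the exponent $1/4$ on the torus.

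These theorems leave the dependence on $d$ undetermined. That dependence matters in generalized moment problems, where the polynomial to be certified changes with $r$.

The basic example is the volume hierarchy of Henrion, Lasserre and Savorgnan [HLS]. Let $X$ be a ball or box containing $S$ in its interior, with truncated quadratic module $Q_r(X)$, and set
$$v_r=\inf\Big\{\int_Xw\,dx:\ w\in Q_r(X),\ w-1\in Q_r\Big\}.$$
Korda and Henrion [KH] proved $v_r-\operatorname{vol}S=O(1/\log\log r)$. The best rates we know of are algebraic, with exponents that decay as $n$ grows [STL]; see also [HL, §1.3].

### New results

**Theorem 1.** Suppose LICQ holds at every point of $S$. There is a constant $C$, depending only on the constraints, such that every polynomial $f$ of degree at most $d$ (with $d\ge1$) that is positive on $S$ satisfies
$$f\in Q_r\qquad\text{for all } r\ge C\,d\,\kappa(f)^{1/4}.$$

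**Theorem 2.** Suppose LICQ holds at a point $x_0\in S$, and that either

- (a) $n-l\ge4$, or
- (b) two inequality constraints, say $g_1$ and $g_2$, vanish at $x_0$.

Then there are $c,d_0>0$ with the following property. For all $d\ge d_0$ and $\kappa\ge2$, there is an $f>0$ on $S$ with $\deg f\le d$ and $\kappa(f)\le\kappa$ such that $f\in Q_r$ forces $r\ge c\,d\,\kappa^{1/4}$.

In case (b), moreover, $g_1g_2+\varepsilon\in Q_r$ forces $\varepsilon\ge cr^{-4}$.

The last assertion proves the conjecture of Baldi and Kočvara on transversal constraints, as recorded in [B+]. It was known for the square, with exponent $8$ in [BS] and exponent $4$ in [B+].

**Theorem 3.** Assume no constraint qualification. There is a constant $C$, depending only on the constraints, such that every $f$ of degree at most $d$ (with $d\ge1$) that is positive on $S$ satisfies
$$f\in Q_r\qquad\text{for all } r\ge C\,d\,\kappa_\square(f)^{1/2}\log^2\big(2d\,\kappa_\square(f)\big).$$

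**Theorem 4.** Suppose $S$ has nonempty interior. There are $c,C>0$ such that, for all large $r$,
$$\frac cr\le v_r-\operatorname{vol}S\le \frac{C\log^2r}{r}.$$
If LICQ holds on $S$, then $v_r-\operatorname{vol}S=\Theta(1/r)$.

Theorem 3 and the logarithmic bound in Theorem 4 use the main theorem of the preprint [ZG], for quadratic polynomials only. All other results are independent of [ZG] and [B+].

### Method

Xiao, Liu and Toh [XLT] *dissolve* a constraint $\gamma=0$ by replacing an objective $f$ with
$$f\circ\mathcal A+\tfrac\beta2|\gamma|^2 .$$
The map $\mathcal A$ does not depend on $f$, fixes the feasible set, and reduces $|\gamma|$ quadratically. They use this to transfer algorithms from unconstrained optimization.

We use it to transfer certificates. We iterate $\mathcal A$ in the complex domain and make the penalty multiplicative, with weight proportional to $d$. This extends every polynomial from $S$ to a cube, while changing its degree and its supremum norm by only constant factors (Proposition 10). On the cube, we use a refinement of the Fefferman–Phong decomposition [FP] due to Lerner and Morimoto [LM].

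The lift to a cube by slack variables follows [HVZ]. A transfer from the cube to LICQ sets, for fixed $f$, is announced in [B+].

## 2. Preliminaries

The letters $d,k,r$ denote positive integers. Constants $C,c>0$ may change from line to line. They never depend on $d,k,r$ or on the polynomial under consideration.

Let $\mathbb T^N=(\mathbb R/2\pi\mathbb Z)^N$. A function on $\mathbb T^N$ is *even* if it is even in each variable. We write $\langle F\rangle$ for the average of $F$ over all sign changes of the variables. The even trigonometric polynomials are exactly the functions
$$\hat p(\theta)=p(\cos\theta_1,\dots,\cos\theta_N)$$
with $p$ a polynomial. The degree of a trigonometric polynomial means its largest degree in a single variable.

Fix a real Schwartz function $K$ whose Fourier transform equals $1$ on $[-1,1]^N$ and vanishes outside $[-2,2]^N$. Put $K_k(u)=k^NK(ku)$. Convolution with $K_k$ fixes all algebraic polynomials, and all trigonometric polynomials of degree at most $k$. It maps bounded periodic functions to trigonometric polynomials of degree at most $2k$.

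Let $W$ be a trigonometric polynomial of degree at most $k$, with values in any Euclidean space. Differentiating $W=K_k*W$ gives
$$|W(u)|\le A(1+k|u|)^2\ \text{ on }\mathbb R^N\quad\Longrightarrow\quad|\partial^\alpha W(0)|\le C_\alpha Ak^{|\alpha|}.\tag{1}$$

Let $T_k$ be the Chebyshev polynomial, and write
$$1-t^2=\omega_k(t)+e_k(t),\qquad e_k=\frac{1-T_k^2}{k^2}=(1-t^2)\Big(\frac{T_k'}{k^2}\Big)^2.\tag{2}$$
We have $|T_k'|\le k^2$ on $[-1,1]$ and $|T_k'|\ge k^2$ outside this interval. Hence $\omega_k\ge0$ on $\mathbb R$, so $\omega_k$ is SOS. On $[-1,1]$, both $\omega_k$ and $e_k$ lie between $0$ and $1-t^2$, and $e_k\le k^{-2}$.

We denote the Fejér kernel by $\Phi_k(\theta)=k^{-1}\big|\sum_{j=0}^{k-1}e^{ij\theta}\big|^2$. We also use two classical facts [BE].

- *Markov–Lukács.* A polynomial of degree at most $2d$ that is nonnegative on $[-1,1]$ equals $a^2+(1-t^2)b^2$, with $\deg a\le d$ and $\deg b\le d-1$.
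- *Schur.* If $\deg b\le d-1$, then $\|b\|_{[-1,1]}\le d\,\|\sqrt{1-t^2}\,b\|_{[-1,1]}$.

## 3. The cube

Let $\mathcal C_r$ be the degree-$r$ truncation of the quadratic module generated by $1-z_1^2,\dots,1-z_N^2$. In this section, constants depend only on $N$.

**Lemma 5.** If $\deg p\le d$ and $|p|\le1$ on $[-1,1]^N$, then $9^N+p\in\mathcal C_{4Nd}$.

*Proof.* We first construct a univariate sampling formula. The kernel $2\Phi_{2d}-\Phi_d$ reproduces trigonometric polynomials of degree at most $d$. Quadrature at the $3d$ nodes $\varphi_\nu=2\pi\nu/(3d)$ is exact in degree less than $3d$. So, for univariate $p$ of degree at most $d$,
$$p=\sum_\nu p(\cos\varphi_\nu)(2A_{2d,\nu}-A_{d,\nu}),\qquad A_{k,\nu}(\cos\theta)=\frac{\Phi_k(\theta-\varphi_\nu)+\Phi_k(\theta+\varphi_\nu)}{6d}.$$
Relabel this as $p=\sum_\mu\pm p(t_\mu)A_\mu$. The $A_\mu$ have degree at most $2d$, are nonnegative on $[-1,1]$, and sum to $3$.

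Write $A_\mu=a_\mu^2+(1-t^2)b_\mu^2$. Applying Schur's inequality to $\sum v_\mu b_\mu$ for all unit vectors $v$ gives $\sum b_\mu^2\le3d^2$ on $[-1,1]$. By (2), $A_\mu=A_\mu^+-A_\mu^-$, where
$$A_\mu^+=a_\mu^2+\omega_db_\mu^2+(b_\mu/d)^2,\qquad A_\mu^-=(T_db_\mu/d)^2.$$
Both are SOS, and $\sum(A_\mu^++A_\mu^-)=3+2\sum A_\mu^-\le9$ on $[-1,1]$.

Relabelling again, we obtain $p=\sum_\mu\pm p(t_\mu)s_\mu$. The signs, nodes and $s_\mu$ do not depend on $p$. Each $s_\mu$ is SOS of degree at most $4d$, and $w=\sum s_\mu\le9$ on $[-1,1]$.

Now apply this formula in each of the $N$ variables. Since $|p|\le1$ on the cube,
$$\prod_iw(z_i)+p=\sum_{\mu_1,\dots,\mu_N}\big(1\pm p(t_{\mu_1},\dots,t_{\mu_N})\big)\prod_is_{\mu_i}(z_i)$$
is SOS. Finally,
$$9^N-\prod_iw(z_i)=\sum_i9^{N-i}\big(9-w(z_i)\big)\prod_{j<i}w(z_j)$$
lies in $\mathcal C_{4Nd}$ by Markov–Lukács. ∎

The next lemma uses the following published result.

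> **Lerner–Morimoto theorem** [LM]. Let $a\ge0$ be a $C^{3,1}$ function on $\mathbb R^N$ with bounded fourth derivatives. Then $a=\sum_{j\le\nu}b_j^2$, where $b_j\in C^{1,1}$ and
> $$\|b_j''\|_\infty^2+\|(b_j'b_j'')'\|_\infty+\|(b_jb_j'')''\|_\infty\le C\|a^{(4)}\|_\infty .$$
> The constants $\nu$ and $C$ depend only on $N$. Products are tensor products, and derivatives are distributional.

**Lemma 6.** Let $F\in C^4(\mathbb T^N)$ be even and nonnegative. For every $k$ there is $q\in\mathcal C_{Ck}$ with $\|F-\hat q\|_{\mathbb T^N}\le C\|F\|_{C^4}k^{-4}$.

*Proof.* Normalize $\|F\|_{C^4}=1$. Use a fixed smooth partition of unity to split $F$ into pieces supported in balls of radius $1$. Apply the Lerner–Morimoto theorem to each piece and periodize. The translates have separated supports, so the bounds persist. Thus $F=\sum_jb_j^2$ with at most $C$ periodic functions $b_j$, each obeying the three bounds.

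*Step 1: a cubic expansion.* Let $b$ be one of the $b_j$. Let $Y$ and $Z$ be the $C^{1,1}$ and Lipschitz representatives of $bb''$ and $b'b''$, respectively. Put $\beta(s)=b(\theta+su)$ for $0\le s\le1$. Then
$$\beta(0)=\beta(s)-s\beta'(s)+O(|u|^2),\qquad \beta''=O(|u|^2).$$
Hence, for almost all $(\theta,u,s)$,
$$\begin{aligned}\beta(0)\beta''(s)&=Y(\theta+su)[u^2]-sZ(\theta+su)[u^3]+O(|u|^4)\\&=Y(\theta)[u^2]+s\,(Y'-Z)(\theta)[u^3]+O(|u|^4).\end{aligned}$$
Integrating against $(1-s)\,ds$ gives
$$b(\theta)b(\theta+u)=b(\theta)^2+b(\theta)b'(\theta)[u]+\tfrac12Y(\theta)[u^2]+\tfrac16(Y'-Z)(\theta)[u^3]+O(|u|^4).\tag{3}$$
By continuity, this holds for all $\theta,u\in\mathbb R^N$.

*Step 2: trigonometric squares.* Put $P=K_k*b$. The bound on $b''$ gives $|P''|\le C$ and $|P-b|\le Ck^{-2}$. Since $K_k$ reproduces cubic polynomials, (3) gives $|b(P-b)|\le Ck^{-4}$. Therefore
$$|P^2-b^2|=|2b(P-b)+(P-b)^2|\le Ck^{-4}.$$

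Write $P_j=K_k*b_j=\sum_IP_{j,I}$, where $P_{j,I}$ is odd in the variables indexed by $I$ and even in the others. Each $P_{j,I}$ is a signed average of reflections of $P_j$, so $|P_{j,I}''|\le C$. Also $\langle P_j^2\rangle=\sum_IP_{j,I}^2$. Since $F$ is even,
$$\Big|F-\sum_{j,I}P_{j,I}^2\Big|\le Ck^{-4}.$$

*Step 3: removing products of constraints.* With $z=\cos\theta$, we have $P_{j,I}=p_{j,I}(z)\prod_{i\in I}\sin\theta_i$ for a polynomial $p_{j,I}$ of degree at most $Ck$. By (2),
$$P_{j,I}^2=\sum_{J\subseteq I}p_{j,I}^2\prod_{i\in J}e_k(z_i)\prod_{i\in I\setminus J}\omega_k(z_i).$$
The terms with $|J|\le1$ lie in $\mathcal C_{Ck}$. Let $q$ be their sum over all $j$ and $I$.

Suppose instead that $J$ contains distinct indices $i,i'$. The function $P_{j,I}$ vanishes when $\theta_i\in\pi\mathbb Z$ or $\theta_{i'}\in\pi\mathbb Z$, and its mixed derivative is bounded. Hence $|P_{j,I}|\le C|\sin\theta_i\sin\theta_{i'}|$. The term indexed by $J$ is therefore nonnegative and at most
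$$k^{-4}\,\frac{P_{j,I}^2}{\sin^2\theta_i\sin^2\theta_{i'}}\le Ck^{-4}.$$
There are at most $C$ such terms. ∎

## 4. Restrictions of polynomials

Both lemmas in this section are elementary for sets with nonempty interior. They are needed to handle equality constraints.

**Lemma 7.** Let $Y\subset\mathbb R^n$ be nonempty, compact and semialgebraic. Every polynomial $p$ of degree at most $d$ agrees on $Y$ with a real polynomial $\tilde p$ of degree at most $d$ such that
$$|\tilde p(z)|\le C_Y^d(1+|z|)^d\|p\|_Y\qquad(z\in\mathbb C^n).$$

*Proof.* We use Sadullaev's theorem [Sa]. Let $V$ be an irreducible complex affine variety, and let $E,E'\subset V$ be compact, with $E$ not pluripolar in $V$. The theorem gives a constant $C$ such that $\|P\|_{E'}\le C^{\deg P}\|P\|_E$ for all polynomials $P$.

If $\|p\|_Y=0$, take $\tilde p=0$. Otherwise normalize $\|p\|_Y=1$. Let
$$E=\{t(1,x):0\le t\le1,\ x\in Y\},$$
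and let $V\subset\mathbb C^{n+1}$ be its Zariski closure, which is a cone. The degree-$d$ homogenization $p^h$ satisfies $\|p^h\|_E=1$.

For each irreducible component $V_i$, the semialgebraic set $E\cap V_i$ is Zariski dense in $V_i$. So it has real dimension $\dim_{\mathbb C}V_i$. It therefore contains a totally real analytic submanifold of that dimension in the regular part of $V_i$, and is not pluripolar in $V_i$. Thus $|p^h|\le C^d$ on $V\cap B$, where $B$ is the open unit ball.

By Cartan's Theorem B, restriction $\mathcal O(B)\to\mathcal O(V\cap B)$ is a continuous surjection of Fréchet spaces. By the open mapping theorem, $p^h|_{V\cap B}$ has a holomorphic extension $G$ with $|G|\le C^d$ on $\frac12B$. The homogeneous part
$$G_d(w)=\frac1{2\pi}\int_0^{2\pi}G(e^{it}w)e^{-idt}\,dt$$
obeys the same bound. It equals $p^h$ on $V$, because $V$ is a cone. Obtain $\tilde p$ by taking real parts of the coefficients of $G_d(1,\cdot)$. ∎

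**Lemma 8.** Suppose LICQ holds on $S$. If $\deg p\le d$ and $p=0$ on $S$, then $p+\varepsilon\in Q_{Cd}$ for every $\varepsilon>0$.

*Proof.* We first show that $-e^2\in Q$ for every polynomial $e$ vanishing on $S$.

Near $a\in S$, the $h_j$ and the active $g_i$ are part of an analytic coordinate system. In these coordinates, $e$ vanishes on an orthant of $\{h=0\}$. So its Taylor series lies in the ideal generated by the $h_j$. By faithful flatness of completion, there is a polynomial $u_a$ with $u_a(a)\neq0$ and $u_ae\in(h)$.

By compactness, a positive multiple $u$ of a finite sum of the $u_a^2$ exceeds $1$ on $S$. Putinar's theorem gives $u-1\in Q$. Hence $-e^2=(u-1)e^2-ue^2\in Q$.

Now fix a Gröbner basis $e_1,\dots,e_s$ of the vanishing ideal of $S$, for a graded order. Then $p=\sum a_ie_i$ with $\deg(a_ie_i)\le d$. For every $\delta>0$,
$$\delta+a_ie_i=\frac{(2\delta+a_ie_i)^2+a_i^2(-e_i^2)}{4\delta}\in Q_{Cd}.$$
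Sum over $i$. ∎

## 5. Dissolving the constraints: proof of Theorem 1

Assume that LICQ holds on $S$. Put $N=n+m$ and $\iota(x)=(x,1-g(x))$. Then $\iota(S)\subset(-1,1)^n\times(0,1]^m$.

Putinar's theorem gives $1-x_j^2\in Q$ and $2-g_i\in Q$. Consequently,
$$1-(1-g_i)^2=\tfrac12\big[g_i(2-g_i)^2+(2-g_i)g_i^2\big]\in Q.$$
It follows that
$$q\in\mathcal C_k\quad\Longrightarrow\quad q\circ\iota\in Q_{Ck}.\tag{4}$$

For $\theta\in\mathbb T^N$, write $\cos\theta=(x,u)\in\mathbb R^n\times\mathbb R^m$ and define
$$\gamma(\theta)=\big(h(x),\ u-1+g(x)\big),\qquad M=\{\theta\in\mathbb T^N:\gamma(\theta)=0\}.$$
The entries of $\gamma$ are even trigonometric polynomials, and $\cos M=\iota(S)$. For $p\in\mathbb R[x]$, we regard $\hat p$ as a function on $\mathbb T^N$ that depends on the first $n$ variables.

The differential $D\gamma$ is surjective on $M$. Indeed, suppose $(\lambda,\mu)^{\top}D\gamma=0$ at a point of $M$. If $g_i$ is inactive, then $\sin\theta_{n+i}\ne0$, so $\mu_i=0$. Since $\sin\theta_j\neq0$ for $j\le n$, we also have $\sum\lambda_j\nabla h_j+\sum\mu_i\nabla g_i=0$. LICQ now gives $(\lambda,\mu)=0$.

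The next lemma is a holomorphic version of [XLT, Lemma 3.4].

**Lemma 9.** There are a bounded open neighbourhood $\Omega$ of $M$ in $(\mathbb C/2\pi\mathbb Z)^N$ and a bounded holomorphic matrix function $E$ on $\Omega$, real at real points, such that
$$\mathcal A^\infty(\theta):=\theta-E(\theta)\gamma(\theta)$$
satisfies $\gamma\circ\mathcal A^\infty=0$. In particular, $\mathcal A^\infty$ fixes $M$ pointwise and maps $\Omega\cap\mathbb T^N$ into $M$.

*Proof.* The right inverse $G=D\gamma^{\top}(D\gamma\,D\gamma^{\top})^{-1}$ is holomorphic and bounded on a complex neighbourhood $\Omega_0$ of $M$. Define the dissolving map $\mathcal A(\theta)=\theta-G(\theta)\gamma(\theta)$. Then $\gamma\circ\mathcal A=R\gamma$, where
$$R(\theta)=I-\int_0^1D\gamma\big(\theta-sG(\theta)\gamma(\theta)\big)\,ds\;G(\theta).$$
The matrix $R$ vanishes on $M$. Shrink $\Omega_0$ so that $\|R\|\le\frac12$ on it.

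As long as the iterates stay in $\Omega_0$,
$$|\gamma(\mathcal A^j\theta)|\le2^{-j}|\gamma(\theta)|,\qquad|\mathcal A^j\theta-\theta|\le C|\gamma(\theta)|.$$
By induction, they stay in $\Omega_0$ for all $\theta$ in a smaller neighbourhood $\Omega$. On $\Omega$ the series
$$E(\theta)=\sum_{j\ge0}G(\mathcal A^j\theta)R(\mathcal A^{j-1}\theta)\cdots R(\theta)$$
converges uniformly, and $\theta-E\gamma=\lim_j\mathcal A^j\theta$. ∎

**Proposition 10 (bounded extension).** If $\deg p\le d$ and $|p|\le1$ on $S$, there is a polynomial $P$ in $N$ variables such that
$$\deg P\le Cd,\qquad P\circ\iota=p\ \text{ on }S,\qquad|P|\le2\ \text{ on }[-1,1]^N.$$

*Proof.* By Lemma 7, we may replace $p$ by a polynomial with the same values on $S$ such that $\hat p$ and $\nabla\hat p$ are bounded by $C^d$ on any fixed strip around $\mathbb T^N$.

Fix $\delta\in(0,1)$ such that $M_\delta=\{\theta\in\mathbb T^N:|\gamma(\theta)|\le\delta\}$ lies in $\Omega$. Fix $\rho>0$ such that the closed complex $4\rho$-neighbourhood of $M_\delta$ also lies in $\Omega$.

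*Step 1: dissolve.* On $\Omega$ we have
$$\hat p\circ\mathcal A^\infty=\hat p-\gamma\cdot H,\qquad H(\theta)=E^{\top}\int_0^1\nabla\hat p(\theta-sE\gamma)\,ds.$$
The function $H$ is holomorphic, real at real points, and satisfies $\|H\|_\Omega\le C^d$. By Lemma 9, $|\hat p-\gamma\cdot H|\le1$ on $M_\delta$.

*Step 2: approximate the multiplier $H$.* We use Ehrenpreis cutoffs. Convolve the indicator of the real $2\rho$-neighbourhood of $M_\delta$ with $k$ copies of a standard mollifier of radius $\rho/k$. The result $\chi_k$ takes values in $[0,1]$, equals $1$ on $M_\delta$, and is supported within distance $3\rho$ of $M_\delta$. It satisfies $|\partial_i^j\chi_k|\le(Ck)^j$ for $j\le k$.

Cauchy's estimates and the Leibniz rule give $|\partial_i^k(\chi_kH)|\le(C_1k)^k\|H\|_\Omega$. So the Fourier coefficient of $\chi_kH$ at $\xi\ne0$ has norm at most $(C_1k/|\xi|_\infty)^k\|H\|_\Omega$. For a large constant $A$ and all $k\ge2N+2$,
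$$\sum_{|\xi|_\infty>Ak}\Big(\frac{C_1k}{|\xi|_\infty}\Big)^k\le Ck^{N+1}(C_1/A)^{k/2}\le2^{-k}.$$
Let $\tilde H$ be the Fourier truncation of $\chi_kH$ to $|\xi|_\infty\le Ak$. Taking $k$ to be a large constant multiple of $d$ gives $|\chi_kH-\tilde H|\le1$ on $\mathbb T^N$.

The trigonometric polynomial $P_1=\hat p-\gamma\cdot\tilde H$ has degree at most $Cd$ and equals $\hat p$ exactly on $M$. It satisfies $|P_1|\le2$ on $M_\delta$ and $|P_1|\le C^d$ on $\mathbb T^N$.

*Step 3: penalize.* Let $\Lambda=1+\|\gamma\|_{\mathbb T^N}^2$, and set
$$P_2=P_1\cdot\big(1-|\gamma|^2/\Lambda\big)^{\beta}.$$
Outside $M_\delta$, the second factor is at most $(1-\delta^2/\Lambda)^\beta$. If the integer $\beta$ is a large constant multiple of $d$, then $|P_2|\le2$ on $\mathbb T^N$. We still have $P_2=\hat p$ on $M$.

Both $M$ and $\hat p$ are invariant under sign changes. So we may define $P$ by $\hat P=\langle P_2\rangle$. ∎

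**Corollary 11.** If $\deg p\le d$ and $|p|\le1$ on $S$, then $3\cdot9^N+p\in Q_{Cd}$.

*Proof.* Take $P$ from Proposition 10. Lemma 5 and (4) give $2\cdot9^N+P\circ\iota\in Q_{Cd}$. Lemma 8 gives $9^N+p-P\circ\iota\in Q_{Cd}$. Add the two. ∎

**Proof of Theorem 1.** Let $\deg p\le d$ and $0\le p\le1$ on $S$. Let $P$ be the extension from Proposition 10. Bernstein's inequality gives $\|\hat P\|_{C^4}\le Cd^4$.

Fix a smooth function $\chi\ge0$ that equals $1$ on $M$ and has compact support in $\Omega\cap\mathbb T^N$. Dissolve a second time, by setting
$$F=\big\langle\chi\cdot(\hat P\circ\mathcal A^\infty)\big\rangle.$$
Then $F$ is even and nonnegative on the whole torus, $F=\hat p$ on $M$, and $\|F\|_{C^4}\le Cd^4$.

Let $k\ge d$. Lemma 6 gives $q\in\mathcal C_{Ck}$ with $\|p-q\circ\iota\|_S\le C(d/k)^4$. By (4), $q\circ\iota\in Q_{Ck}$. The residual $p-q\circ\iota$ has degree at most $Ck$. Applying Corollary 11 to it, after scaling, yields
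$$p+C_0(d/k)^4\in Q_{Ck}\tag{5}$$
for a constant $C_0\ge1$.

Given $f>0$ on $S$, take $p=(f-\min_Sf)/\max_Sf$ and $k=\lceil d\,(C_0\kappa(f))^{1/4}\rceil$. Then (5) gives
$$f/\max\nolimits_Sf=p+1/\kappa(f)\in Q_{Ck}.\qquad∎$$

## 6. Lower bounds: proof of Theorem 2

We compose the two quartic obstructions used for the cube in [BS, B+] with Chebyshev polynomials. Throughout, $k$ is odd.

*Case (a).* Put $D=4$ and let
$$q(y)=y_1^4+y_2^2y_3^2+y_3^2y_4^2+y_4^2y_2^2-4y_1y_2y_3y_4.$$
This form is nonnegative but not SOS [CL].

By LICQ, there is a point $a\in S$ near $x_0$ at which all $g_i$ are positive. After renumbering, the functions $\ell_j=(x_j-a_j)/2$, for $j\le4$, are part of a coordinate system on $\{h=0\}$ at $a$. The implicit function theorem gives an analytic semialgebraic map $\phi$, from a neighbourhood of $0\in\mathbb R^4$ into $S$, with $\ell_j\circ\phi=y_j$ and $g_i\circ\phi>0$. Set
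$$f_k=q\big(T_k(\ell_1),\dots,T_k(\ell_4)\big).$$

*Case (b).* Put $D=2$ and $q(y)=y_1^2y_2^2$. By LICQ, there is an analytic semialgebraic map $\psi$ near $0\in\mathbb R^2$ such that $h\circ\psi=0$, $g_i(\psi(t))=t_i$ for $i=1,2$, and $g_i\circ\psi>0$ for $i\ge3$. Put $\phi(y)=\psi(y_1^2,y_2^2)$. Define the polynomial $\tau_k$ by $\tau_k(t^2)=T_k(t)^2$, and set
$$f_k=\tau_k(g_1)\tau_k(g_2).$$

In both cases $\deg f_k\le Ck$, $0\le f_k\le8$ on $S$, and
$$f_k(\phi(y))=q\big(T_k(y_1),\dots,T_k(y_D)\big).$$

**Claim.** If $f_k+\varepsilon\in Q_r$, then $\varepsilon\ge c(k/r)^4$.

The claim implies the theorem. For the first assertion, take $k$ odd and comparable to $d$, with $\deg f_k\le d$, and let $f=f_k+8/(\kappa-1)$. For the second, note that $f_1=g_1g_2$ in case (b).

*Proof of the claim.* Put $\eta=k/r$. Since $f_k(\phi(0))=0$, we have $\varepsilon\ge0$. We may assume $\varepsilon\le\eta^4$.

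Let $s_0=1$ and $s_i=\sqrt{g_i\circ\phi}$, except that in case (b) we take $s_1=y_1$ and $s_2=y_2$. Fix $\delta\in(0,1)$ such that $\phi$ and the $s_i$ are holomorphic near the closed polydisc of radius $2\delta$.

Write the multipliers in the certificate as $\sigma_i=|P_i|^2$, where each $P_i$ is a vector of polynomials. Put $U=(s_i\,P_i\circ\phi)_{i\ge0}$. For real $y\in[-\delta,\delta]^D$, we have $|U|^2=f_k\circ\phi+\varepsilon$. Since $|T_k(t)|\le k|t|$ on $[-1,1]$ for odd $k$,
$$|U(y)|\le C\eta^2(1+r|y|)^2.\tag{6}$$

*Bounding the derivatives at $0$.* On $Y=\phi([\delta/2,\delta]^D)$, all $g_i$ are bounded below by a positive constant. Hence $|P_i|\le C\eta^2r^2$ on $Y$. Apply Lemma 7 to $v\cdot P_i$ for real unit vectors $v$. By the identity theorem, the replacement polynomial has the same composition with $\phi$. Therefore $|U|\le C^r\eta^2$ on the complex polydisc of radius $2\delta$.

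Let $W$ be the Taylor polynomial of $U$ at $0$ whose degree is a sufficiently large constant multiple of $r$. Then $|U-W|\le\eta^2$ on $[-\delta,\delta]^D$, so $W$ also satisfies (6). Apply (1) to $W(\delta\sin u_1,\dots,\delta\sin u_D)$ and use the chain rule. This gives
$$|\partial^\alpha U(0)|\le C\eta^2r^{|\alpha|}\qquad(|\alpha|\le4).$$

*Passing to a limit.* The Taylor coefficients $v_\alpha$, $|\alpha|\le4$, of $\eta^{-2}U(z/r)$ are thus uniformly bounded. Since $T_k(t)=\pm kt+O(t^3)$,
$$\Big|\sum_{|\alpha|\le4}v_\alpha z^\alpha\Big|^2\equiv\varepsilon\eta^{-4}+q(z)\quad\text{modulo terms of degree at least }5.\tag{7}$$
In case (b), each component of $U$ is even in $y_1$ or in $y_2$, so $v_{(1,1)}=0$.

If the claim fails, then $\varepsilon\eta^{-4}\to0$ along a sequence of certificates. The Gram matrices $(v_\alpha\cdot v_\beta)$ are bounded and have fixed size, so a subsequence converges. Factoring the limit gives vectors that satisfy (7) with zero constant term.

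Comparing terms of degrees $0$ and $2$ shows that $v_\alpha=0$ for $|\alpha|\le1$. Hence $q=\big|\sum_{|\alpha|=2}v_\alpha z^\alpha\big|^2$. In case (a), this makes $q$ a sum of squares, which is false. In case (b), it reads
$$z_1^2z_2^2=|v_{(2,0)}z_1^2+v_{(0,2)}z_2^2|^2.$$
The coefficients of $z_1^4$ and $z_2^4$ force both vectors to vanish, again a contradiction. ∎

## 7. Arbitrary constraints: proof of Theorem 3

We use the case of degree two of [ZG, Theorem 1.1].

> **Zhao–Gan theorem.** Let $Q$ be Archimedean, and fix a norm on the polynomials of degree at most $2$. There is a constant $C$ such that the following holds for $0<\delta\le1$. If $p$ is such a polynomial, has norm at most $1$, and satisfies $p\ge\delta$ on $S$, then $p\in Q_r$ for $r\ge C\delta^{-1/2}\log^2(2/\delta)$.

We glue quadratic majorants with a squared kernel. Squared kernels appear in [GKV], and [ZG] use one to glue local models on the torus.

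Fix $a<1$ with $S\subset(-a,a)^n$, and put $B=[-a,a]^n$. Suppose that $\deg p\le d$, $|p|\le1$ on $[-1,1]^n$, and $p\ge0$ on $S$. Let $k\ge d$.

*Local models.* By Bernstein's inequality, the first and second derivatives of $p$ are $O(d^2)$ on $B$. For $y\in B$ and a suitable constant $C_1$, the quadratic
$$p_y(x)=p(y)+\nabla p(y)\cdot(x-y)+C_1d^2|x-y|^2+d^2k^{-2}$$
therefore satisfies
$$d^2k^{-2}\le p_y(x)-p(x)\le Cd^2\big(|x-y|^2+k^{-2}\big)\qquad(x\in B).\tag{8}$$
Its coefficients are $O(d^2)$, and $p_y\ge d^2k^{-2}$ on $S$. The Zhao–Gan theorem gives $p_y\in Q_{Ck\log^2(2k)}$, uniformly in $y$.

*The kernel.* Let $\psi=\Phi_k/\|\Phi_k\|_{L^2(-\pi,\pi)}$. Then
$$0\le\psi(\theta)\le Ck^{1/2}(1+k|\theta|)^{-2}\qquad(|\theta|\le\pi).\tag{9}$$
Define polynomials $b_\varphi$ by $b_\varphi(\cos\theta)=\psi(\theta-\varphi)+\psi(\theta+\varphi)$. For $t=\cos\theta\in[-a,a]$, the angle $2\theta$ stays away from $2\pi\mathbb Z$. So (9) gives
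$$\int_0^\pi b_\varphi(t)^2\,d\varphi=1+(\psi*\psi)(2\theta)=1+O(k^{-2}),\qquad\int_0^\pi b_\varphi(t)^2(t-\cos\varphi)^2\,d\varphi=O(k^{-2}).\tag{10}$$

*Gluing.* For $\varphi\in[0,\pi]^n$, let $y(\varphi)$ be the point of $B$ nearest to $\cos\varphi$. Set
$$q(x)=\int_{[0,\pi]^n}p_{y(\varphi)}(x)\prod_ib_{\varphi_i}(x_i)^2\,d\varphi.$$
A convex set in a finite-dimensional space contains the mean of every integrable random vector with values in it. Hence $q\in Q_{Ck\log^2(2k)}$.

As a polynomial, $q$ has degree at most $Ck$. For $x\in B$ we have $|x-y(\varphi)|\le|x-\cos\varphi|$, so (8) and (10) give $\|p-q\|_B\le C(d/k)^2$. Apply Lemma 5 to $p-q$ on the cube $B$, using $a^2-x_i^2\in Q$. This gives
$$p+C(d/k)^2\in Q_{Ck\log^2(2k)}.$$
Finally, take $p=(f-\min_Sf)/(2\|f\|_{[-1,1]^n})$ and $k=\lceil C'd\,\kappa_\square(f)^{1/2}\rceil$, with $C'$ sufficiently large. ∎

## 8. Volume: proof of Theorem 4

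Rescale so that $X\subset[-1,1]^n$.

*Upper bounds.* Let $J(u)=\prod_i\psi(u_i)^2$, with $\psi$ as in (9) for $k=d$. This is a probability density on $\mathbb T^n$ with $\int|u|J\le C_2/d$.

Let $\hat\chi$ be the convolution of $J$ with the indicator of
$$\{\theta:\operatorname{dist}(\cos\theta,S)\le2C_2/d\}.$$
This defines a polynomial $\chi$ of degree at most $Cd$, with $0\le\chi\le1$ on the cube. Put $\rho(x)=\operatorname{dist}(x,\partial S)$. Markov's inequality for the density $J$ gives $\chi\ge\frac12$ on $S$, and
$$|\chi-\mathbf 1_S|\le C\min\{1,(d\rho)^{-1}\}\quad\text{on the cube}.$$

The boundary $\partial S$ lies in the zero set of a nonzero polynomial. So the part of the cube where $\rho\le t$ has volume at most $Ct$ [W]. Summing over dyadic ranges of $\rho$ gives
$$\int_X|\chi-\mathbf 1_S|^2\le C/d.$$

Now set
$$w=\chi^2\big(1+2(1-\chi)+12(1-\chi)^2\big).$$
This polynomial is SOS, and direct expansion shows that
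$$w-1=(1-\chi)^2\,(12\chi^2-2\chi-1).$$
The last factor is at least $1$ on $S$, and has absolute value at most $9$ on the cube. Hence $w-1\in Q_{Cd}$ under LICQ, by Theorem 1. In general, $w-1\in Q_{Cd\log^2(2d)}$ by Theorem 3.

The two formulas for $w$ also give $|w-\mathbf 1_S|\le C|\chi-\mathbf 1_S|^2$. So $\int_Xw\le\operatorname{vol}S+C/d$. Take $d$ of order $r$ under LICQ, and of order $r/\log^2r$ in general.

*Lower bound.* Let $k>r$ be odd, and define $s$ on $[-1,1]$ by $s(\cos\theta)=\operatorname{sgn}\sin((k+1)\theta)$ for $0\le\theta\le\pi$. Its sine series shows that $s$ is orthogonal on $[-1,1]$ to all polynomials of degree less than $k$. Direct summation gives $\big|\int_0^1s\big|=\tan\frac{\pi}{2k+2}$. Taking $k\le r+2$ yields the classical bound
$$\|p-\mathbf 1_{[0,1]}\|_{L^1[-1,1]}\ge c/r\qquad(\deg p\le r).\tag{11}$$

Consider the lines parallel to the first axis that meet the interior of $S$. Each meets $S$ in finitely many intervals and points. So each contains a segment in $X$ on which $\mathbf 1_S$ is a step function with its jump at the midpoint. For a set of these lines of positive measure, the segments can be given a common positive length.

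Any feasible $w$ has degree at most $r$ and satisfies $w\ge\mathbf 1_S$ on $X$. By (11) and Fubini's theorem,
$$\int_Xw-\operatorname{vol}S=\|w-\mathbf 1_S\|_{L^1(X)}\ge c/r.\qquad∎$$

## 9. What remains open

Our constants are not explicit in terms of the constraints. In Theorem 3, the dependence on $\kappa_\square$ is optimal at fixed degree by [B+, ZG], and a factor $d$ is necessary. We do not know whether the logarithm of $d$ is needed there, or whether the logarithm in Theorem 4 is needed when LICQ fails.

## References

- [B+] A. Taveira Blomenhofer, S. Gribling, D. Henrion, M. Korda, P. Kumar, V. Magron, L. Slot, L. F. Vargas, J. Vera, *Optimal degree bounds for sum-of-squares representations*, arXiv:2610.24638.
- [BE] P. Borwein, T. Erdélyi, *Polynomials and Polynomial Inequalities*, Springer, 1995.
- [BM] L. Baldi, B. Mourrain, *On the effective Putinar's Positivstellensatz and moment approximation*, Math. Program. 200 (2023).
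- [BMP] L. Baldi, B. Mourrain, A. Parusiński, *On Łojasiewicz inequalities and the effective Putinar's Positivstellensatz*, J. Algebra 662 (2025).
- [BS] L. Baldi, L. Slot, *Degree bounds for Putinar's Positivstellensatz on the hypercube*, SIAM J. Appl. Algebra Geom. 8 (2024).
- [CL] M.-D. Choi, T.-Y. Lam, *Extremal positive semidefinite forms*, Math. Ann. 231 (1977).
- [FP] C. Fefferman, D. H. Phong, *On positivity of pseudo-differential operators*, Proc. Natl. Acad. Sci. USA 75 (1978).
- [GKV] S. Gribling, E. de Klerk, J. C. Vera, *Squared polynomial approximation kernels for the hypercube*, arXiv:2605.31496.
- [HL] D. Henrion, J. B. Lasserre, *Volume of quasi-homogeneous sublevel sets*, arXiv:2607.29269.
- [HLS] D. Henrion, J. B. Lasserre, C. Savorgnan, *Approximate volume and integration for basic semialgebraic sets*, SIAM Rev. 51 (2009).
- [HVZ] O. Heijmans-Kuryatnikova, J. C. Vera, L. F. Zuluaga, *Degree bounds for Positivstellensätze of general semialgebraic sets*, arXiv:2605.15821.
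- [KH] M. Korda, D. Henrion, *Convergence rates of moment-sum-of-squares hierarchies for volume approximation of semialgebraic sets*, Optim. Lett. 12 (2018).
- [LM] N. Lerner, Y. Morimoto, *On the Fefferman–Phong inequality and a Wiener-type algebra of pseudodifferential operators*, Publ. RIMS 43 (2007), 329–371.
- [NS] J. Nie, M. Schweighofer, *On the complexity of Putinar's Positivstellensatz*, J. Complexity 23 (2007).
- [P] M. Putinar, *Positive polynomials on compact semi-algebraic sets*, Indiana Univ. Math. J. 42 (1993).
- [Sa] A. Sadullaev, *An estimate for polynomials on analytic sets*, Math. USSR-Izv. 20 (1983).
- [STL] C. Schlosser, M. Tacchi, A. Lazarev, *Convergence rates for the moment-SoS hierarchy*, arXiv:2402.00436.
- [W] R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993).
- [XLT] N. Xiao, X. Liu, K.-C. Toh, *Dissolving constraints for Riemannian optimization*, arXiv:2203.10319.
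- [ZG] Y. Zhao, T. Gan, *Sharp degree bounds for Putinar certificates in terms of the positivity margin via analytic sums of squares*, arXiv:2610.26976.
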